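\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\hT{\widehat{T}}
\newcommand\hL{\widehat{L}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Chow stability of smooth subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Chow stability of smooth complex subvarieties of $\PP^N$ of small codimension $c$, with no assumption on their degree or their equations. For $c\geq 2$ and $N\geq 66c^4$, we prove that such a variety, if nondegenerate, is Chow stable or is a complete intersection of quadrics. In this range, Hartshorne's conjecture on complete intersections therefore holds for all varieties that are not stable, and for all varieties with a nonzero vector field. The proof combines the Hilbert--Mumford criterion with a positivity property of the normal bundle twisted by $\cO(-2)$.
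\end{abstract}

\maketitle

\section{Introduction}
A subvariety $X\subset\PP^N$ of codimension $c$ over $\CC$ is determined by its Chow form, the equation of the locus of $(c-1)$-planes meeting $X$. It is called \emph{Chow stable} if this form has closed orbit and finite stabilizer under $SL_{N+1}(\CC)$. In codimension one, the discriminant shows that every smooth hypersurface of degree at least three is stable (cf.~\cite[Proposition 4.2]{MFK94}). In higher codimension smoothness is not enough: the cubic scroll in $\PP^4$ is unstable (cf.~\cite{Mo80}).

One expects such examples to disappear when $N$ is large compared with $c$. Indeed, Hartshorne \cite{Ha74} conjectured that a smooth $X$ with $\dim X>2c$ is a complete intersection. This is known under bounds on the degree of $X$ or of its equations (cf.~\cite{BV74,Ra83,BEL91,IR13}). Without such bounds it remains open, as far as we know, for every $c\geq 2$ and however large $N$ is.

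The available stability results also need information beyond smoothness. Lee \cite{Le08} proved stability when the Chow hypersurface has log canonical threshold greater than $(N+1)/\deg X$. Benoist \cite{Be14} proved the stability of smooth complete intersections of certain multidegrees in a parameter space of equations, and left their Hilbert stability open.

Here we extend the classical theorem on hypersurfaces to every codimension, without assuming anything about the equations. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X\subset\PP^N$ be a smooth irreducible nondegenerate subvariety of codimension $c\geq 2$, and assume that $N\geq 66c^4$. If $X$ is not a complete intersection of quadrics, then $X$ is Chow stable.
\end{theorem}

\begin{remark}
We make no claim about the Chow points of complete intersections of quadrics, where our estimates leave no margin. The bound $66c^4$ has not been optimized, and our method does not reach the linear range of Hartshorne's conjecture.
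\end{remark}

For a nondegenerate complete intersection, all equations have degree at least two, so the twisted normal bundle $\cN(-2)$ is globally generated. Our substitute for the equations is a numerical form of this property, which holds for any smooth variety of small codimension (Proposition \ref{prop:pos}). Its simplest consequence reads as follows, where $H$ is the hyperplane class.

\begin{theorem}\label{thm:chern}
Let $X\subset\PP^N$ be smooth, irreducible and nondegenerate, of codimension $c\geq2$ and dimension $n\geq 2c^2+3c$. Then $c_k(\cN(-2))=\gamma_kH^k$ with integers $\gamma_k\geq 0$. Moreover, either $X$ is a complete intersection of quadrics, or $\deg X\geq 3\cdot 2^{c-1}$.
\end{theorem}

The idea of producing sections of twists of $\cN$ from lines through a general point goes back to Ran \cite{Ra83}. We use many general points at once, together with the second fundamental form. The resulting positivity bounds the multiplicities of the Chow form, and these bounds feed into the Hilbert--Mumford criterion.

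By Theorem \ref{thm:main}, a nondegenerate counterexample to Hartshorne's conjecture with $N\geq 66c^4$ would have to be stable. In particular, the conjecture holds in this range for varieties with continuous symmetries.

\begin{corollary}\label{cor:aut}
Let $X\subset\PP^N$ be smooth, irreducible and nondegenerate, of codimension $c\geq1$, with $N\geq 66c^4$. If $H^0(X,T_X)\neq0$, then $X$ is a quadric hypersurface.
\end{corollary}

\section{Normal bundles in small codimension}

\subsection{Notation}\label{ss:not}
Let $\PP^N=\PP(V)$ be the space of lines in $V=\CC^{N+1}$. Throughout, $X\subset \PP^N$ is smooth, irreducible and nondegenerate, of degree $d$, codimension $c\geq2$ and dimension $n\geq 2c^2+3c$. For a linear subspace $L\subset\PP^N$ we write $\hL\subset V$ for its cone. The affine tangent spaces of $X$ form a bundle $\hT$ of rank $n+1$, with exact sequences
\[
0\to\hT\to V\otimes\cO_X\to\cN(-1)\to0,\qquad
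0\to\cO_X(-1)\to\hT\to T_X(-1)\to0 .
\]
We need three classical theorems (see also \cite[Chapter 3]{Laz04}).
\begin{itemize}
\item[(BL)] (Barth, Larsen \cite{Ba70,La73}.) The restriction $H^k(\PP^N,\ZZ)\to H^k(X,\ZZ)$ is bijective for $k\leq n-c$.
\item[(Z1)] (Zak \cite{Za93}.) The locus where a given hyperplane is tangent to $X$ has dimension at most $c-1$.
\item[(Z2)] (Zak \cite{Za93}, Fulton--Hansen \cite{FH79}.) If $n>2c$, then $X$ is linearly normal and its embedded tangent spaces cover $\PP^N$.
\end{itemize}
By (BL), we have $\Pic(X)=\ZZ H$ and $c_k(\cN(-2))=\gamma_kH^k$ in cohomology, with $\gamma_k\in\ZZ$. By (Z2), a general $v\in V$ gives a section of the globally generated bundle $\cN(-1)$ with nonempty zero locus. Hence
\begin{equation}\label{eq:e}
c_c(\cN(-1))=eH^c\quad\text{with } e>0 .
\end{equation}
For any bundle $Q$ of rank $r$ we have
\begin{equation}\label{eq:twist}
\begin{aligned}
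c_r(Q)&=\sum_{k=0}^r2^{r-k}c_k(Q(-2))H^{r-k},\\
c_{r-1}(Q)&=\sum_{k=0}^{r-1}\frac{r-k}{2}\,2^{r-k}c_k(Q(-2))H^{r-1-k}.
\end{aligned}
\end{equation}
In particular, the self-intersection formula $c_c(\cN)=dH^c$ gives
\begin{equation}\label{eq:deg}
d=\sum_{k=0}^c2^{c-k}\gamma_k .
\end{equation}

\subsection{Linear sections}
For a linear subspace $L\subset\PP^N$, let
\[
\Sigma(L)=\{x\in X\cap L\mid \hT_x+\hL\neq V\}
\]
be the locus where $L$ is not transversal to $X$. We fix the integer
\[
m=\lceil N/2\rceil+c-1,
\]
and note that $m\leq N/2+c\leq n$.

\begin{lemma}\label{lem:sec}
We have $\dim\Sigma(L)\leq N-\dim L+c-2$. If $\dim L\geq m$, then $X\cap L$ has pure codimension $c$ in $L$.
\end{lemma}

\begin{proof}
At each point of $\Sigma(L)$, some hyperplane containing $L$ is tangent to $X$. The hyperplanes containing $L$ form a family of dimension $N-\dim L-1$, so (Z1) gives the first claim. A component of $X\cap L$ of dimension at least $\dim L-c+1$ lies in $\Sigma(L)$. This forces $2\dim L\leq N+2c-3<2m$.
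\end{proof}

\subsection{The second fundamental form}
The second fundamental form $S^2T_X\to\cN$ (cf.~\cite{GH79}) induces a bundle map
\[
\mathrm{II}:S^2\hT\to\cN(-2).
\]
A hyperplane $\xi$ tangent to $X$ at $x$ is a point of $\PP(\cN_x^\vee)$. It gives a quadratic form $\mathrm{II}_\xi$ on $\hT_x$, defined up to a scalar. Let $B\subset X$ be the set of points at which $\mathrm{II}_\xi=0$ for some $\xi$.

\begin{lemma}\label{lem:B}
We have $\dim B\leq 2c-2$.
\end{lemma}

\begin{proof}
Let $Z$ be an irreducible component of the set of pairs $(x,\xi)$ with $\mathrm{II}_\xi=0$. In a local parametrization $\varphi(z_0,\ldots,z_n)$ of the cone over $X$, these pairs are described by
\[
\xi(\partial_\alpha\varphi)=\xi(\partial_\alpha\partial_\beta\varphi)=0\quad\text{for all }\alpha,\beta .
\]
Differentiating the first equations along an arc in $Z$ and using the second ones, we get $\xi'(\partial_\alpha\varphi)=0$. So $\xi'$ lies in the annihilator of $\hT_x$, which has dimension $c$ and contains $\xi$. The projection $Z\to\PP(V^\vee)$ thus has generic rank at most $c-1$, and its image has dimension at most $c-1$. Its fibres have dimension at most $c-1$ by (Z1).
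\end{proof}

We can now state the positivity of $\cN(-2)$ in the form that we need.

\begin{proposition}\label{prop:pos}
Let $g:Y\to X$ be a morphism from an irreducible projective variety, and let $k\geq0$ satisfy
\[
\dim Y-k\geq(k+c+2)c .
\]
Then there are finitely many $k$-dimensional subvarieties $W_\alpha\subset Y$ (possibly none) and rational numbers $a_\alpha>0$ such that
\[
g^\ast H^{\dim Y-k}\cap[Y]=\sum_\alpha a_\alpha[W_\alpha]\quad\text{in }H_{2k}(Y,\QQ),
\]
and $g^\ast\cN(-2)$ is globally generated on each $W_\alpha$.
\end{proposition}

\begin{proof}
Put $r=k+c$. Intersect $Y$ with the pullbacks of $\dim Y-k-rc\geq 2c$ general hyperplanes. This gives an effective cycle $Y_1$ of dimension $k+rc$, possibly zero. By Lemma \ref{lem:B}, its support does not meet $g^{-1}(B)$.

Choose general vectors $v_1,\ldots,v_r\in V$. They define a section of $g^\ast\cN(-1)^{\oplus r}$, general in a space of sections generating this bundle. Its zero locus $W$ on the support of $Y_1$ is therefore empty or of pure dimension $k$. By \cite[Proposition 14.1]{Fu98} and \eqref{eq:e}, $W$ supports an effective cycle of class
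\[
c_c(g^\ast\cN(-1))^r\cap[Y_1]=e^r\,g^\ast H^{\dim Y-k}\cap[Y].
\]

Along $W$ the vectors $v_s$ are sections of $g^\ast\hT$, so the $\mathrm{II}(v_s,v_s)$ are sections of $g^\ast\cN(-2)$. It remains to see that they generate. Consider the tuples $(y,\xi,v_1,\ldots,v_r)$ such that $y$ lies in the support of $Y_1$, the hyperplane $\xi$ is tangent to $X$ at $g(y)$, and
\[
v_s\in\hT_{g(y)},\qquad \mathrm{II}_\xi(v_s,v_s)=0\qquad(1\leq s\leq r).
\]
Since $g(y)\notin B$, the form $\mathrm{II}_\xi$ is nonzero, and each $v_s$ moves in a set of dimension $n$. So these tuples form a set of dimension at most
\[
(k+rc)+(c-1)+rn=r(N+1)-1 .
\]
This set cannot dominate $V^r$. For general $v_1,\ldots,v_r$, no $\xi$ annihilates all the $\mathrm{II}(v_s,v_s)$ at a point of $W$, as required.
\end{proof}

\begin{corollary}\label{cor:lin}
Let $P\subset X$ be a linear subspace of dimension $i$, where $n-i\geq(i+c+2)c$. Let $L\subset\PP^N$ be a linear subspace of dimension $n+1-i$. Then $\hL\not\subset\hT_x$ for some $x\in P$.
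\end{corollary}

\begin{proof}
Otherwise $\cN(-1)|_P$ is a quotient of the trivial bundle with fibre $V/\hL$, of rank $i+c-1$. This is absurd for $i=0$. For $i\geq1$ the kernel has rank $i-1$, so the degree $i$ part of $c(\cN(-1))^{-1}$ vanishes on $P$. On $X$ this class is a multiple of $H^i$, hence it is zero.

Proposition \ref{prop:pos}, with $Y=X$ and $k=i$, gives an $i$-dimensional subvariety $W$ on which $\cN(-1)$ is ample. The degree of our class on $W$ is, up to sign, the top self-intersection of the ample tautological bundle on the projectivization of $\cN(-1)|_W$. This is nonzero, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:chern}]
Proposition \ref{prop:pos} gives a subvariety $W\subset X$ of dimension $c$ on which $\cN(-2)$ is globally generated. Hence $\gamma_k\geq0$ for all $k$. If $\gamma_1\geq1$, then $d\geq2^c+2^{c-1}$ by \eqref{eq:deg}.

Suppose that $\gamma_1=0$. Then $\cN(-2)|_W$ is trivial, so $\gamma_k=0$ for all $k\geq1$. Thus $d=2^c$ and $c(\cN)=(1+2H)^c$. By Riemann--Roch, $X$ has the Hilbert polynomial of a complete intersection of $c$ quadrics. As $K_X=\cO_X(2c-N-1)$, Kodaira vanishing gives
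\[
h^0(\cO_X(2))=\binom{N+2}{2}-c .
\]
So there is a $c$-dimensional space $U$ of quadrics containing $X$. We claim that the map $U\otimes\cO_X\to\cN^\vee(2)$ is generically bijective.

If not, every point of $X$ lies on the vertex of some quadric in $\PP(U)$. Then the vertex $L$ of one of these quadrics satisfies $\dim(X\cap L)\geq n-c+1$. Let $q$ be the rank of this quadric, which is the codimension of $L$. If $q\geq c$, a subspace of codimension $c$ containing $L$ contradicts Lemma \ref{lem:sec}. If $q<c$, project $X$ from $L$ to $\PP^{q-1}$. The image lies in a quadric, so the fibres have dimension at least $n-q+2$. They lie in linear subspaces of codimension $q-1$, and this again contradicts Lemma \ref{lem:sec}.

The claim follows. Since $\cN^\vee(2)$ has trivial determinant, the map is an isomorphism. So $c$ quadrics meet transversally along $X$. As $\deg X=2^c$, their intersection has no other component by B\'ezout's inequality \cite[Example 8.4.2]{Fu98}.
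\end{proof}

\section{Multiplicities of the Chow form}

\subsection{The incidence variety}
We view the Chow form of $X$ as a polynomial $\Phi(a_1,\ldots,a_c)$ on $V^c$, of degree $d$ in each vector. It defines a divisor on the Grassmannian $\Gr(c,V)$ of $(c-1)$-planes in $\PP^N$. This divisor is $\pi_\ast[I]$, where
\[
I=\{(x,\Lambda)\in X\times \Gr(c,V)\mid x\in\Lambda\}
\]
and $\pi$ is the second projection. We write $s(Z,M)$ for the Segre class of a subscheme $Z\subset M$.

\begin{lemma}\label{lem:mult}
Let $L\subset\PP^N$ be a linear subspace, and let $\Lambda\subset L$ be a $(c-1)$-plane disjoint from $\Sigma(L)$. Then the restriction of $\Phi$ to $\Gr(c,\hL)$ is nonzero, and its multiplicity at $\Lambda$ is
\[
\mu=\int c(\cN)\cap s(X\cap\Lambda,\Lambda).
\]
\end{lemma}

\begin{proof}
Let $G\subset\Gr(c,\hL)$ be the open set of planes disjoint from $\Sigma(L)$, and let $I_G=\pi^{-1}(G)$. The universal plane over $G$ is smooth over $L$. By transversality, $I_G$ is a smooth subscheme of it of codimension $c$, whose normal bundle is the pullback of $\cN$. Since $I_G$ has pure dimension $\dim G-1$, the form $\Phi$ is nonzero on $G$ and has divisor $\pi_\ast[I_G]$.

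The fibre of $I_G$ over $\Lambda$ is the scheme $Z=X\cap\Lambda$. By the compatibility of Segre classes with proper pushforward \cite[Proposition 4.2]{Fu98}, we have $\mu=\int s(Z,I_G)$. The class $c(T_M)\cap s(Z,M)$ does not depend on the smooth variety $M$ containing $Z$ \cite[Example 4.2.6]{Fu98}. On $Z$ we have $c(T_{I_G})=c(T_\Lambda)c(\cN)^{-1}$. Therefore $s(Z,I_G)=c(\cN)\cap s(Z,\Lambda)$.
\end{proof}

\subsection{General planes in a linear subspace}

\begin{proposition}\label{prop:general}
Assume that $X$ is not a complete intersection of quadrics. Let $P\subset L$ be linear subspaces of dimensions $i\geq2c^2+3c$ and $N+2c-2-i$. Then for general $A\in\widehat P^{\,c}$ and $A'\in\hL^c$,
\[
\ord_{\tau=0}\Phi(A+\tau A')\leq\Big(\frac c2-\frac16\Big)d .
\]
\end{proposition}

\begin{proof}
Let $\Lambda\subset P$ be the plane spanned by $A$. Lemma \ref{lem:sec} gives $\dim\Sigma(L)\leq i-c$, so $\Lambda$ misses $\Sigma(L)$. The order in question is thus the number $\mu$ of Lemma \ref{lem:mult}. There are two cases.

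(i). Suppose that $P\subset X$. Then $\mu=\int_\Lambda c_{c-1}(\cN)$. By \eqref{eq:twist}, \eqref{eq:deg} and Theorem \ref{thm:chern},
\[
\mu=\frac{cd}2-\frac12\sum_{k=1}^ck\,2^{c-k}\gamma_k\leq\frac{cd}2-\frac{d-2^c}2\leq\frac{cd}2-\frac d6 .
\]

(ii). Suppose that $P\not\subset X$. Blow up the scheme $X\cap P$ in $P$, and let $g:E\to X\cap P$ be the exceptional divisor. The surjection $g^\ast\cN^\vee\to\cO_E(-E)$ makes $\cO_E(E)$ a subbundle of $g^\ast\cN$. Let $Q$ be the quotient, of rank $c-1$. Then
\[
c(\cN)\cap s(X\cap P,P)=g_\ast\big(c(Q)\cap[E]\big).
\]
The part of dimension $i-c$ of this class is the intersection product $X\cdot P$ \cite[Proposition 6.1]{Fu98}, which has degree $d$. Since $\Lambda$ is general in $P$, its preimage in the blowup is the blowup of $\Lambda$ along $X\cap\Lambda$. Hence
\[
d=\int_Ec_{c-1}(Q)H^{i-c},\qquad\mu=\int_Ec_{c-2}(Q)H^{i-c+1}.
\]

For $0\leq k\leq c-1$, put $q_k=\int_Ec_k(Q(-2))H^{i-1-k}$. Each component of $E$ has dimension $i-1$, and $i-1-k\geq i-c\geq(k+c+2)c$. So Proposition \ref{prop:pos} applies to it. The quotient $Q(-2)$ of $g^\ast\cN(-2)$ is globally generated on each of the resulting subvarieties, whence $q_k\geq0$. Now \eqref{eq:twist} gives
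\[
\mu=\sum_{k}\frac{c-1-k}2\,2^{c-1-k}q_k\leq\frac{c-1}2\sum_k2^{c-1-k}q_k=\frac{c-1}2\,d .\qedhere
\]
\end{proof}

\subsection{Planes through a point}
When $P$ has small dimension we take only one of the $c$ vectors in $\widehat P$. The estimate then comes from intersecting with a tangent hyperplane, a device familiar from Pukhlikov's work \cite{Pu98}.

\begin{proposition}\label{prop:point}
Let $P\subset M\subsetneq L$ be linear subspaces of dimensions $i$, $m$ and $n+1-i$, where $n-i\geq(i+c+2)c$. Then there are $a\in\widehat P$, $b\in\hL$ and $a_2,\ldots,a_c\in\widehat M$ with
\[
\ord_{\tau=0}\Phi(a+\tau b,a_2,\ldots,a_c)\leq d/2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sec}, $X\cap M$ has codimension $c$ in $M$. Projecting from any point $x\in M$, we see that a general $(c-1)$-plane in $M$ through $x$ meets $X$ at most at $x$. If $P\not\subset X$, we take $x=[a]\in P\smallsetminus X$ and obtain order zero.

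Suppose that $P\subset X$. By Corollary \ref{cor:lin}, there are a point $x=[a]\in P$ and a hyperplane $\xi$, tangent to $X$ at $x$, which does not contain $L$. Choose a subspace $M'$ of dimension $m+1$ with $M\subset M'\subset L$ and $M'\not\subset\xi$. By Lemma \ref{lem:sec}, both $X'=X\cap M'$ and $X'\cap\xi$ are proper linear sections of $X$. They are therefore Cohen--Macaulay schemes of degree $d$. The equation of $\xi$ lies in the square of the maximal ideal of $\cO_{X',x}$, so
\[
2\mult_xX'\leq\mult_x(X'\cap\xi)\leq d .
\]

Let $\Lambda'$ be a general $c$-plane in $M'$ through $x$. Then $X\cap\Lambda'$ is finite, of length $\mult_xX'$ at $x$. The plane $\Lambda=\Lambda'\cap M$ is a general $(c-1)$-plane in $M$ through $x$, so it contains no other point of $X$. Let $a,a_2,\ldots,a_c$ span $\Lambda$, and let $b$ span $\Lambda'$ together with them. On the hyperplanes of $\Lambda'$, the form $\Phi$ restricts to the Chow form of the zero-cycle $X\cap\Lambda'$. This is a product of linear forms, one for each point counted with its length. Along the pencil spanned by $a+\tau b,a_2,\ldots,a_c$, only the linear form of $x$ vanishes at $\tau=0$, and it vanishes simply. The order is thus $\mult_xX'\leq d/2$.
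\end{proof}

\section{Stability of the Chow point}
In this section we assume that $N\geq66c^4$ and that $X$ is not a complete intersection of quadrics.

\subsection{Numerical criterion}
A nontrivial one-parameter subgroup of $SL(V)$ acts on a suitable basis by $e_i\mapsto t^{u_i}e_i$, where
\[
u_0\leq u_1\leq\cdots\leq u_N,\qquad\sum_iu_i=0,\qquad u_N>0 .
\]
Let $P_i\subset\PP^N$ be the span of $e_0,\ldots,e_i$. Give the $i$-th coordinate of each argument of $\Phi$ the weight $u_i$. Define the rational number $f$ by letting $df$ be the smallest weight of a monomial of $\Phi$. By the Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK94}, $X$ is Chow stable if and only if $f<0$ for every such subgroup.

To bound $f$, we use the following observation. If $a_1(t),\ldots,a_c(t)$ are vectors of Laurent polynomials whose $i$-th coordinates have order at least $u_i$ for all $i$, then
\begin{equation}\label{eq:test}
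df\leq\ord_{t=0}\Phi(a_1(t),\ldots,a_c(t)).
\end{equation}
The hypothesis holds for sums of vectors of the form $t^{u_j}v$ with $v\in\widehat P_j$.

\begin{lemma}\label{lem:ineq}
Put $i_0=2c^2+3c$ and $K=11c^2$. Then
\begin{align}
f&\leq cu_m,\label{eq:I}\\
f&\leq\tfrac12u_i+(c-1)u_m+\tfrac12u_{N-c+1-i}&&\text{for }0\leq i<K,\label{eq:II}\\
f&\leq\big(\tfrac c2+\tfrac16\big)u_i+\big(\tfrac c2-\tfrac16\big)u_{N+2c-2-i}&&\text{for }i_0\leq i<m.\label{eq:III}
\end{align}
\end{lemma}

\begin{proof}
A general $(c-1)$-plane in $P_m$ misses $X$ by Lemma \ref{lem:sec}. This gives \eqref{eq:I}.

Let $0\leq i<K$ and $j=n+1-i=N-c+1-i$. As $N\geq66c^4$, we have $K\leq m<j$ and $i+(i+c+2)c\leq18c^3\leq n$. Apply Proposition \ref{prop:point} to $P_i\subset P_m\subset P_j$, and let $\mu\leq d/2$ be the resulting order. For general $\tau\in\CC$, the order in $t$ of
\[
\Phi(t^{u_i}a+\tau t^{u_j}b,\ t^{u_m}a_2,\ldots,t^{u_m}a_c)
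\]
is $(d-\mu)u_i+\mu u_j+(c-1)du_m$. Since $u_i\leq u_j$, \eqref{eq:test} gives \eqref{eq:II}.

Let $i_0\leq i<m$ and $j=N+2c-2-i$, so that $i\leq j\leq N$. Apply Proposition \ref{prop:general} to $P_i\subset P_j$, and let $\mu$ be the resulting order. For general $\tau$, the order in $t$ of $\Phi(t^{u_i}A+\tau t^{u_j}A')$ is $(cd-\mu)u_i+\mu u_j$. This gives \eqref{eq:III}.
\end{proof}

\subsection{Combining the inequalities}
As in \cite{Be14}, each low weight is now paired with a high one. Compared with the symmetric pairing $i\leftrightarrow N-i$, inequality \eqref{eq:III} has better coefficients but loses $2c-2$ in the index, while \eqref{eq:II} gains $c-1$. We mix the two until the better coefficients have paid for the loss.

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Suppose that $f\geq0$. Then $z=u_m\geq0$ by \eqref{eq:I}. Put
\[
\rho=\frac{3c-1}{3c+1},\qquad
y_k=\begin{cases}u_{N-k}-z&\text{if }0\leq k\leq N-m,\\0&\text{if }k>N-m.\end{cases}
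\]
The sequence $y=(y_k)$ is nonnegative and nonincreasing. By \eqref{eq:II} and \eqref{eq:III},
\begin{equation}\label{eq:two}
\begin{aligned}
-u_i&\leq y_{i+c-1}+(2c-1)z&&(0\leq i<K),\\
-u_i&\leq\rho\,(y_{i-2c+2}+z)&&(i_0\leq i<m).
\end{aligned}
\end{equation}
Let $p_i=0$ for $i<i_0$, $p_i=1/3$ for $i_0\leq i<K$, and $p_i=1$ for $i\geq K$. For each $i<m$, combine the two lines of \eqref{eq:two} with coefficients $1-p_i$ and $p_i$, and sum over $i$. Since $\sum_iu_i=0$, we obtain
\begin{equation}\label{eq:sum}
\sum_ky_k+(N-m+1)z=-\sum_{i<m}u_i\leq\Psi(y)+\big((2c-1)K+\rho m\big)z,
\end{equation}
where
\[
\Psi(y)=\sum_{i\geq0}(1-p_i)\,y_{i+c-1}+\rho\sum_{i\geq i_0}p_i\,y_{i-2c+2}.
\]

We first compare the coefficients of $z$. From $m\leq N/2+c$ we get
\[
N-(1+\rho)m\geq\frac N{3c+1}-2c\geq(2c-1)K,
\]
because $(3c+1)\big((2c-1)K+2c\big)=66c^4-11c^3-5c^2+2c\leq N$. So the coefficient of $z$ is strictly larger on the left of \eqref{eq:sum}.

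Next we claim that $\Psi(y)<\sum_ky_k$ unless $y=0$. By linearity, it suffices to treat the sequence with $y_k=1$ for $k<T$ and $y_k=0$ for $k\geq T$, where $T\geq1$. If $T\leq c-1$, then $\Psi(y)=0$ since $i_0\geq3c$. If $T\geq c$, put $x=T-c+1$ and $S(x)=\sum_{0\leq i<x}p_i$. Then
\[
\Psi(y)=x-S(x)+\rho S(x+3c-3),
\]
and we must show that
\begin{equation}\label{eq:step}
\rho S(x+3c-3)-S(x)<c-1 .
\end{equation}
If $x+3c-3\leq K$, then $S(x+3c-3)\leq S(x)+c-1$, and \eqref{eq:step} holds because $\rho<1$. Otherwise
\[
S(x)\geq\frac{K-3c-i_0}3=3c^2-2c>(c-1)(3c+1),
\]
so $(1-\rho)S(x)>2(c-1)$. The left side of \eqref{eq:step} is at most $3(c-1)-(1-\rho)S(x)$, which is less than $c-1$. This proves the claim.

Now \eqref{eq:sum} forces $z=0$ and $y=0$. Hence $u_N=0$, a contradiction. So $f<0$ for every nontrivial one-parameter subgroup, and $X$ is Chow stable.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:aut}]
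A nonzero vector field makes the automorphism group of $X$ infinite. For $c=1$ the result is then the theorem of Matsumura and Monsky \cite{MM64}. Let $c\geq2$. Since $\Pic(X)=\ZZ H$ and $X$ is linearly normal, every automorphism of $X$ extends to $\PP^N$. So the Chow point of $X$ has infinite stabilizer, and $X$ is a complete intersection of quadrics by Theorem \ref{thm:main}. But a smooth complete intersection of at least two quadrics has a finite group of projective automorphisms \cite{Be13}, a contradiction.
\end{proof}

\end{document}
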